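\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\AAA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sK}{\mathsf{K}}
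\newcommand{\rU}{\mathrm{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\std}{\mathrm{std}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\cInd}{\mathrm{c}\mbox{-}\mathrm{Ind}}

\title{Ihara's lemma for unitary groups of division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Clozel, Harris and Taylor conjectured that mod $\ell$ automorphic forms on the definite unitary group of a division algebra, localized at a non-Eisenstein maximal ideal, have generic socle at every split place $v$. We prove this without any local hypothesis at $v$ or at $\ell$, under conditions at the places where the algebra ramifies. When the nonzero local invariants are $\pm1/n$, every non-Eisenstein ideal is allowed. For other invariants we assume residual irreducibility over the $\ell$-th cyclotomic extension. In every rank this gives division algebras for which the conjecture holds in full for all $\ell$ outside an explicit finite set.
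\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $p\neq\ell$ be primes. In the language of representations, Ihara's lemma \cite{Ihara} concerns the mod $\ell$ cohomology of modular curves with infinite level at $p$. It says that the non-Eisenstein part of this cohomology has no one-dimensional $\GL_2(\QQ_p)$-submodule. The lemma underlies level raising and the passage from minimal to non-minimal $R=\TT$ theorems. Clozel, Harris and Taylor \cite{CHT} conjectured an analogue in any rank, for the definite unitary groups attached to division algebras.

Let $\sF$ be a CM field containing an imaginary quadratic field $\sK$, with maximal totally real subfield $\sF^+$. Let $\sD$ be a central division algebra over $\sF$ of degree $n\geq2$, with an involution $\dagger$ of the second kind. Let $G$ be the associated unitary group over $\sF^+$, and assume that it is compact at all real places. Let $\Sigma$ be the set of places of $\sF^+$ above which $\sD$ ramifies. These places split in $\sF$. We write $q_u$ for the residue cardinality of a place $u$.

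Fix a place $v\nmid\ell$ of $\sF^+$ which splits in $\sF$ and is not in $\Sigma$, so that $G(\sF^+_v)\cong\GL_n(\sF_v)$. Put $\Lambda=\overline\FF_\ell$. For a compact open subgroup $K^v\subseteq G(\AAA_f^v)$, let
$$\cA(K^v)=C^\infty(G(\sF^+)\backslash G(\AAA_f)/K^v,\Lambda).$$
The group $\GL_n(\sF_v)$ acts on this space, and so does the unramified Hecke algebra $\TT^S$ away from a finite set $S$. A maximal ideal $\fm$ in its support has a Galois representation $\rho_\fm\colon\Gal_\sF\to\GL_n(\Lambda)$. One calls $\fm$ \emph{non-Eisenstein} if $\rho_\fm$ is irreducible.

\begin{conj}[{\cite[Conjecture B]{CHT}}]\label{conj}
If $\fm$ is non-Eisenstein, every irreducible $\GL_n(\sF_v)$-submodule of $\cA(K^v)_\fm$ is generic.
\end{conj}

We prove the following.

\begin{thm}\label{main}
Let $\fm$ be non-Eisenstein. Assume that:
\begin{enumerate}[(i)]
\item for each $u\in\Sigma$, the algebra $\sD_u$ is a division algebra, $q_u$ is odd, and $\ell\nmid|\GL_n(\FF_{q_u})|$;
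\item $n$ is odd or $|\Sigma|$ is even;
\item either the invariant of $\sD_u$ is $\pm1/n$ for each $u\in\Sigma$, or $\rho_\fm|_{\Gal_{\sF(\zeta_\ell)}}$ is irreducible.
\end{enumerate}
Then every irreducible $\GL_n(\sF_v)$-submodule of $\cA(K^v)_\fm$ is generic.
\end{thm}

Nothing is assumed about $q_v$ modulo $\ell$, the field $\sF_v$, the restriction of $\rho_\fm$ to $v$ or to the places above $\ell$, or the level. Under the first alternative in (iii), the hypotheses involve only $\sD$ and $\ell$.

\begin{cor}\label{cor-main}
Assume that $\sD$ splits above $2$, that its nonzero local invariants are $\pm1/n$, and that $n$ is odd or $|\Sigma|$ is even. If $\ell\nmid\prod_{u\in\Sigma}|\GL_n(\FF_{q_u})|$, then Conjecture \ref{conj} holds for all $v$, all $K^v$ and all non-Eisenstein $\fm$.
\end{cor}

For $n=3$ the corollary applies to every division algebra which splits above $2$.

\begin{rmk}
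The closest earlier work is that of Yang \cite{Yang} and Boyer \cite{Boyer1,Boyer2}. Yang assumes that $\ell$ is banal at $v$, that $\rho_\fm$ is unramified at $v$ with regular semisimple Frobenius, that $\sF_v$ is a nontrivial unramified extension of $\QQ_p$, and that $\fm$ is generic at an auxiliary prime. Boyer treats the case $q_v\equiv1\pmod\ell$ and banal cases under further assumptions on $\rho_\fm$. For $q_v\equiv 1$, the version of \cite{Boyer2} that we consulted assumes irreducibility over $\sF(\zeta_\ell)$ and the existence of a potentially diagonalizable automorphic lift. We know of no division algebra of degree $n\geq3$ for which the conjecture had been proved in full for a given $\ell$.

These papers use the similitude group. Theorem \ref{main} holds for it too, since restriction to cosets of the unitary group embeds its automorphic forms in a finite sum of spaces $\cA(K^v)$.
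\end{rmk}

\begin{rmk}
We do not prove all of Conjecture \ref{conj}, and because of (i)--(iii) our theorem does not contain the results just cited. The banality in (i) makes the local parameter at $u$ multiplicity free. The oddness of $q_u$ serves only to quote basic uniformization. Condition (ii) comes from the parity constraint on the inner forms of an even unitary group.
\end{rmk}

The proof has three parts. Suppose that $\pi\subseteq\cA(K^v)_\fm$ is irreducible and not generic.

First we enlarge the Galois image. At a place $w$ with $q_w$ close to $1$ in $\ZZ_\ell$, we construct flat deformations of the compact induction from $\GL_n(O_w)$. They deform the space of automorphic forms without changing its rank. The condition that $\pi$ remains a submodule is therefore given by a bounded number of equations, however many places are used. So $\pi$ survives at a point with values in $\FF[[z]]$ whose monodromy group contains a maximal torus of $\GL_n$. We pass to the limit by ultrapatching \cite{Scholze}. Points of this kind go back to Skinner and Wiles \cite{SW}, and patching was applied to Ihara's lemma for Shimura curves by Manning and Shotton \cite{MS}.

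Next we prove Ihara's lemma at this point for the inner forms of $G$ that come from Hermitian spaces. Following Burger and Sarnak \cite{BS}, we restrict automorphic forms to $\rU(n-1)$. A non-generic submodule gives an equation in the Bernstein center of $\GL_{n-1}$. We compare it with an auxiliary norm relation, of the kind familiar from Euler systems, and with class field theory. The result is a Galois representation of dimension $n-1$ sharing too many eigenvalues with one of dimension $n$.

The group $G$ itself has no subgroup $\rU(n-1)$. In the last part we connect it to a Hermitian group by a chain of Shimura varieties. As in \cite{Yang} we use Igusa stacks, but we use them at the places of $\Sigma$ and at inert places, and never at $v$. At inert places we use maps of the kind introduced by Xiao and Zhu \cite{XZ}. For even $n$ we use Ribet's device of reducing one Shimura variety at two places \cite{Ribet}. The main local input is Theorem \ref{local}. It obtains a representation of the division algebra of invariant $a/n$, extended by zero on $\Bun_n$, as a shifted direct summand of a Hecke transform of a Steinberg representation.

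The paper is arranged as follows.

In \S\ref{s-prep} we recall the Galois representations and prove a lemma on restriction to $\GL_{n-1}$.

In \S\ref{s-def} we construct the deformation and study its monodromy.

In \S\ref{s-herm} we treat Hermitian spaces.

In \S\ref{s-local} we prove the local theorem on $\Bun_n$.

In \S\ref{s-proof} we compare the inner forms of $G$ and deduce Theorem \ref{main}.

\subsection{Notations and Conventions}
Condition (i) implies $\ell>n$, which we assume throughout. We let $\FF\subset\Lambda$ be a finite field containing $\FF_{\ell^2}$, and enlarge it freely. The ring $\AAA_f$ is the ring of finite adeles of $\sF^+$. A split place of $\sF^+$ and a chosen place of $\sF$ above it are denoted by the same letter. Frobenius elements are geometric, and $\varepsilon$ is the mod $\ell$ cyclotomic character. We write $\ch$ for a characteristic polynomial and $\Res(\cdot,\cdot)$ for a resultant. Parabolic induction, written $\times$, and Jacquet functors are normalized.

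\section{Preliminaries on representations}\label{s-prep}

\subsection{Unitary groups and Galois representations}
Put $T=\Sigma\cup\{v\}$. We may shrink the level. So we fix $K^T=\prod_{w\notin T}K_w$ such that $K^TK_T$ is neat for every compact open $K_T\subseteq G_T$. We take $S$ to contain all places above $2$, above $\ell$ and above the residue characteristics of $T$, and all places where $K_w$ is not hyperspecial. From now on $\TT^S$ has coefficients in $\FF$. For a definite unitary group $I$, put $\cA(I)=C^\infty(I(\sF^+)\backslash I(\AAA_f),\FF)$.

For a place $w$ of $\sF$ not above $S$, let $P_w\in\TT^S[X]$ be the Hecke polynomial. Its roots are $q_w^{(n-1)/2}$ times the Satake parameters of the base change.

\begin{thm}\label{galois}
Let $I$ be a definite unitary group of rank $n$, let $K$ be a neat level which is hyperspecial outside $S$, and let $B$ be the image of $\TT^S$ in $\End\,\cA(I)^K$.
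\begin{enumerate}
\item There is a continuous $n$-dimensional pseudo-representation $\rho$ of $\Gal_\sF$ over $B$ with $\ch\rho(\Frob_w)=P_w$ for almost all $w$. It is the reduction of one in characteristic zero which, at every split place prime to $\ell$, is compatible with the local Langlands and Jacquet--Langlands correspondences up to semisimplification.
\item If $\fm$ is non-Eisenstein, then $\rho$ is a representation over $B_\fm$. There is a continuous map $A\colon\Gal_{\sF^+}\smallsetminus\Gal_\sF\to\GL_n(B_\fm)$ such that, for a fixed sign and all $h\in\Gal_\sF$,
$$A(hg)=\rho(h)A(g),\qquad\rho(g^2)=\pm\varepsilon(g)^{1-n}A(g)\,{}^tA(g)^{-1}.$$
\end{enumerate}
\end{thm}
\begin{proof}
See \cite[Propositions 3.3.4, 3.4.2 and 3.4.4]{CHT}, and \cite{Guer} for Hermitian spaces. The map $A$ records the extension of $\rho$ to a homomorphism into the group $\mathcal G_n$ of \cite{CHT}.
\end{proof}

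\subsection{Restriction to $\GL_{n-1}$}
Let $E$ be a $p$-adic field, $p\neq\ell$, with uniformizer $\varpi$ and residue field $\FF_q$. By \cite{HM}, the characteristic polynomial of a Frobenius lift corresponding to $\varpi$ has coefficients in the integral Bernstein center of $\GL_n(E)$. We obtain a monic polynomial $\chi_n(X)$ of degree $n$, with invertible constant term, whose coefficients act on every smooth $\Lambda[\GL_n(E)]$-module. It has two properties which can be checked in characteristic zero. On parabolic inductions and Jacquet modules, $\chi_{a+b}=\chi_a\chi_b$. If $\xi$ is a smooth character of $E^\times$ with values in a commutative $\Lambda$-algebra, twisting by $\xi\circ\det$ replaces $\chi_n(X)$ by $\xi(\varpi)^n\chi_n(X/\xi(\varpi))$.

Let $J=\GL_{n-1}(O_E)$, and let $\Delta$ be the largest quotient of $\FF_q^\times$ of $\ell$-power order. Let $J'$ be the kernel of $\det\colon J\to\Delta$, and let $\Nm=\sum_{\delta\in\Delta}\delta$.

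\begin{lemma}\label{BZ}
Let $\Pi$ be a smooth $\Lambda[\GL_n(E)]$-module, and consider the operator
$$\cR=\Res\big(\chi_n(X),\chi_{n-1}(q^{-1/2}X)\big)$$
on $\Pi$, where $\chi_{n-1}$ acts through the restriction to $\GL_{n-1}(E)$.
\begin{enumerate}
\item If $\Pi$ has no Whittaker functional, then $\cR^{n-1}\Pi=0$.
\item In general, $\cR^{n-1}\Pi^J\subseteq\Nm(\Pi^{J'})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal W_j$ be the compactly induced Gelfand--Graev representation of $\GL_j(E)$. The Bernstein--Zelevinsky filtration \cite[III.1]{Vig} of $\Pi|_{\GL_{n-1}}$ has graded pieces
$$|\det|^{1/2}\Pi^{(j)}\times\mathcal W_{j-1},\qquad1\leq j\leq n.$$
The piece $\Pi_0=\Pi^{(n)}\otimes\mathcal W_{n-1}$ is a submodule. Let $j<n$. The derivative $\Pi^{(j)}$ is a quotient of a Jacquet module, so on the $j$-th piece $\chi_{n-j}(X)$ divides $\chi_n(X)$. It also divides $\chi_{n-1}(q^{-1/2}X)$. Hence $\cR$ kills this piece, and $\cR^{n-1}\Pi\subseteq\Pi_0$. This proves (1).

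As a $J$-module, $\Pi_0$ is a direct sum of modules induced from characters of pro-$p$ subgroups. Its invariants under the first congruence subgroup are therefore projective over $\Lambda[\GL_{n-1}(\FF_q)]$. So $\Pi_0^{J'}$ is projective over $\Lambda[\Delta]$, and $\Pi_0^J=\Nm(\Pi_0^{J'})$.
\end{proof}

\section{Deformations with large monodromy}\label{s-def}

\subsection{Deforming the universal unramified representation}
Let $E$ be as above, with $q\equiv1\pmod{\ell^{i+1}}$. In this subsection $\Delta$ denotes the quotient of $\FF_q^\times$ of order $\ell^i$. Let $\mathrm{Iw}$ be the Iwahori subgroup of $\GL_n(E)$, and $\mathrm{Iw}'$ the kernel of $\mathrm{Iw}\to\Delta^n$. The Hecke algebra of $\mathrm{Iw}'$ has a basis $(T_w)$ indexed by $(\varpi^\ZZ\times\Delta)^n\rtimes S_n$. It is presented by the braid relations and the quadratic relations
$$T_s^2=qT_{s^2}+\frac{q-1}{\ell^i}\sum_{\delta\in\Delta}T_{\alpha_s^\vee(\delta)}T_s,$$
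as follows from \cite{Vig2}. Over $\FF$ it is thus the group algebra. Let $\varphi_j$ and $\sigma_j$ be the elements given by $\varpi$ and by a fixed generator of $\Delta$ in the $j$-th coordinate.

\begin{lemma}\label{P}
Let $R=\FF[y]/(y^{\ell^i})$ and $f\in\FF[X]$. There is a smooth $R[\GL_n(E)]$-module $\cP$ such that:
\begin{enumerate}
\item $\cP$ is free over $R$, and $\cP/y\cong\cInd_{\GL_n(O_E)}^{\GL_n(E)}\FF$;
\item $\Hom_{R[\GL_n(E)]}(\cP,\Pi)$ is the module of $S_n$-invariant vectors in $\Pi^{\mathrm{Iw}'}$ on which $\sigma_j=1+yf(\varphi_j)$ for all $j$.
\end{enumerate}
If $\Pi=\Pi_0\otimes_\FF R$ and $\Pi_0^{\mathrm{Iw}'}$ is free over $\FF[\Delta^n]$, then the module in (2) is free over $R$ and commutes with base change in $R$.
\end{lemma}
\begin{proof}
The elements $x_j=\sigma_j-1-yf(\varphi_j)$ commute and satisfy $x_j^{\ell^i}=0$. They make $N=\cInd_{\mathrm{Iw}'}^{\GL_n(E)}R$ a module over $R'=R[x_1,\dots,x_n]/(x_j^{\ell^i})_j$. It is flat over $R$, and $N/y$ is free over $R'/y=\FF[\Delta^n]$. Hence $N$ is free over $R'$. So $N/(x_1,\dots,x_n)$ is free over $R$, with reduction $\cInd_{\mathrm{Iw}}^{\GL_n(E)}\FF$.

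The group $S_n$ permutes the $x_j$ and has order prime to $\ell$. Let $\cP$ be the module of $S_n$-coinvariants of this quotient. Modulo $y$, averaging over $S_n$ is averaging over $\GL_n(O_E)$. This gives (1) and (2). The last assertion holds because $\Pi^{\mathrm{Iw}'}$ is free over $R'$, by the same argument.
\end{proof}

\subsection{Passage to the limit}\label{ss-limit}
Fix a non-principal ultrafilter on the positive integers. ``Most $i$'' will mean all $i$ in some member of it, and data indexed by $i$ need only be given for most $i$.

\begin{defn}
A \emph{deformation} of $\fm$ consists of a ring $\cO=\FF[[z]]$ and, for each $i$:
\begin{enumerate}
\item a quotient $R_i=\cO/z^{N_i}$, where $N_i\to\infty$ along the ultrafilter;
\item a finite set $Q_i$ of split places outside $S$, no place lying in infinitely many $Q_i$;
\item an $R_i[G_{Q_i}]$-module $\cP_i$ which is a tensor product of base changes of modules from Lemma \ref{P};
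\item a homomorphism $\theta_i\colon\TT^{S\cup Q_i}\to R_i$ which lifts $\fm$ and factors through the Hecke algebra of some space $\cA(G)^K$.
\end{enumerate}
\end{defn}

Theorem \ref{galois} attaches $\rho_i$ and $A_i$ to $\theta_i$. Let $\kappa$ be an algebraic closure of $\FF((z))$. The limit along the ultrafilter is a homomorphism $\prod_iR_i\to\cO\subset\kappa$. Put
$$\TT=\prod_i\TT^{S\cup Q_i},\qquad\Gamma=\prod_i\Gal_\sF,\qquad\Gamma_0=\prod_i\Gal_{\sF(\zeta_{\ell^\infty})}.$$
In the limit we obtain $\theta\colon\TT\to\cO$ and a representation $\rho\colon\Gamma\to\GL_n(\cO)$, which is residually irreducible. We also obtain $A(g)\in\GL_n(\cO)$ for each $g\in\prod_i(\Gal_{\sF^+}\smallsetminus\Gal_\sF)$. We call such elements $g$ \emph{outer}.

The deformation can be applied to any inner form $G'$ of $G$ which is identified with $G$ over $\AAA_f^T$. For a bounded below complex $C$ of smooth $\FF[G'(\AAA_f)]$-modules, put
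$$C_i=R\Hom_{R_i[K^{T\cup Q_i}\times G_{Q_i}]}(\cP_i,C\otimes R_i),\qquad C_\theta=\Big(\big(\prod_iC_i\big)\otimes^L_{\prod R_i}\kappa\Big)_\theta.$$
Here the product is taken in smooth $G'_T$-modules, and the subscript denotes localization at the kernel of $\theta\colon\TT\otimes\kappa\to\kappa$.

The ring $R_i$ is self-injective, so Lemma \ref{P}(1) gives $R\Hom_{R_i}(\FF,C_i)=R\Gamma(K^T,C)$. Let $K_T$ have pro-order prime to $\ell$, and suppose that $R\Gamma(K^TK_T,C)$ has finite total dimension. The minimal injective resolution of $C_i^{K_T}$ is then a finite complex of free $R_i$-modules whose ranks do not depend on $i$. In all our applications it follows that $C_\theta$ has bounded, admissible cohomology.

Let $C=\cA(I)$ with $I$ definite. By neatness and Lemma \ref{P}, $C_i^{K_T}$ is a free $R_i$-module with reduction $\cA(I)^{K^TK_T}$. Suppose that a sequence $(f_i)$ represents a $\TT$-eigenvector in the lattice $(\prod_iC_i^{K_T})\otimes\cO$. Then for each $N$ and most $i$, the vector $f_i$ is an eigenvector modulo $z^N$ for all of $\TT^{S\cup Q_i}$. Indeed, otherwise we could choose an offending operator for each $i$. If the limit eigenvalue is $\theta$, the same argument shows that these eigenvalues are $\theta_i\bmod z^N$.

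Let $\bar H=\rho_\fm(\Gal_{\sF(\zeta_{\ell^\infty})})$. Let $M_0\subseteq M\subseteq\GL_{n,\kappa}$ be the Zariski closures of $\rho(\Gamma_0)$ and $\rho(\Gamma)$.

\begin{thm}\label{deform}
Let $\fm$ be non-Eisenstein and let $\pi\subseteq\cA(K^v)_\fm$ be irreducible. There is a deformation of $\fm$ with the following properties.
\begin{enumerate}
\item $\pi\otimes\kappa$ embeds in $\cA(G)_\theta$.
\item Let $h\in\bar H$ be semisimple and let $\alpha$ be an eigenvalue of $h$. The projector onto the $\alpha$-eigenspace lifts to an idempotent $e\in\mathrm M_n(\cO)$ such that $1+te\in M_0$ for all $t\in\kappa\smallsetminus\{-1\}$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that $K^v=K^TK_\Sigma$ with $K_\Sigma$ small, and that $\pi$ and all the eigenvalues $\alpha$ are defined over $\FF$. By \cite{Dat-fin} there is a presentation
$$(\cInd_U^{G_v}\FF)^b\to(\cInd_U^{G_v}\FF)^a\to\pi\to0$$
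with $U$ an open pro-$p$ subgroup and $b\geq a$. Let $r=\dim\cA(K^v)_\fm^U$ and $c_0=\binom{br}{ar}$.

Introduce $c_0+1$ variables for each pair $(h,\alpha)$, and let $\mathbf y$ be the set of all these variables. For each pair choose $f\in\FF[X]$ which takes the value $1$ at $\alpha$ and vanishes at the other eigenvalues of $h$. For each $i$ and each variable $y$ of this pair, Chebotarev's theorem gives a new split place $w_{i,y}$ with $q_{w_{i,y}}\equiv1\pmod{\ell^{i+1}}$ and $\rho_\fm(\Frob_{w_{i,y}})=h$. These places form $Q_i$. Apply Lemma \ref{P} at $w_{i,y}$ with the polynomial $f^{\ell^i}$. Let $\cP_i'$ be the tensor product of the resulting modules, a module over $R_i'=\FF[\mathbf y]/(y^{\ell^i})_{y\in\mathbf y}$.

The module $\Hom(\cP_i',\cA(G)^{K^{v,Q_i}U}\otimes R_i')_\fm$ is free of rank $r$ over $R'_i$ for large $i$. After a choice of basis, the presentation of $\pi$ gives a $br\times ar$ matrix over $R_i'$. These matrices have a limit $\Psi$ over $\FF[[\mathbf y]]$. At the origin the kernel of $\Psi$ is $\Hom(\pi,\cA(K^v)_\fm)\neq0$. So the $c_0$ maximal minors of $\Psi$ generate a proper ideal.

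Let $\fq$ be a minimal prime over this ideal. It has height at most $c_0$ by Krull's theorem. Hence each pair $(h,\alpha)$ has a variable outside $\fq$. Choose a local homomorphism $\FF[[\mathbf y]]/\fq\to\cO=\FF[[z]]$ under which these variables remain nonzero. The kernel of $\Psi$ over $\cO$ is nonzero and is stable under the commutative algebra $\TT$. After a finite extension of $\cO$ it contains a primitive eigenvector. As explained above, this vector is represented by eigenvectors modulo $z^{N_i}$, where $N_i\leq i$ and $N_i\to\infty$. Their eigenvalues $\theta_i$, together with $\cP_i=\cP_i'\otimes R_i$, form a deformation satisfying (1).

For (2), take a variable $y$ of the pair $(h,\alpha)$ which is nonzero in $\cO$. Let $\gamma\in\Gamma$ and $s\in\Gamma_0$ be the sequences of Frobenius lifts and tame generators at the places $w_{i,y}$. Local-global compatibility at level $\mathrm{Iw}'$ (see \cite[\S2.2]{ACC}) says that $\ch\rho_i(s_i^k\gamma_i^l)$ acts on our eigenvector as
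$$\prod_j(X-\sigma_j^k\varphi_j^l)=\prod_j\big(X-(1+yf(\varphi_j)^{\ell^i})^k\varphi_j^l\big)\qquad(k,l\geq0).$$
The right side is symmetric in the $\varphi_j$, so it is determined by $\ch\rho_i(\gamma_i)$. Let $\beta_j$ be the eigenvalues of $\rho(\gamma)$. Then $f(\beta_j)^{\ell^i}$ tends to $\epsilon_j=1$ if $\beta_j$ lifts $\alpha$, and to $\epsilon_j=0$ otherwise. In the limit,
$$\ch\rho(s^k\gamma^l)=\prod_j\big(X-(1+\epsilon_jy)^k\beta_j^l\big).$$

Since $\rho_i(s_i)\equiv1\pmod z$ and $q_{w_{i,y}}\to1$ in $\ZZ_\ell$, the matrices $\rho(s)$ and $\rho(\gamma)$ commute. Let $e\in\cO[\rho(\gamma)]$ be the idempotent belonging to the eigenvalues that lift $\alpha$. By the last formula, the semisimple part of $\rho(s)$ is $1+ye$. It lies in $M_0$. As $1+y$ has infinite order, (2) follows.
\end{proof}

\subsection{The monodromy group}
We fix a deformation as in Theorem \ref{deform} for the rest of the paper. The extension $\sF(\zeta_{\ell^\infty})/\sF$ is procyclic. By Clifford theory, $\rho_\fm|_{\bar H}=V_1\oplus\dots\oplus V_d$, where the $V_j$ are irreducible, pairwise non-isomorphic, and cyclically permuted by $\Gal_\sF$. Since $d\leq n<\ell$, we have $d=1$ if $\rho_\fm$ is irreducible over $\sF(\zeta_\ell)$.

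\begin{lemma}\label{levi}
The tori $\Lambda[h]^\times$, for $h\in\bar H$ semisimple, generate $\prod_j\GL(V_j)$.
\end{lemma}
\begin{proof}
They generate a closed connected subgroup $L$, and $\Lie L$ contains every semisimple element of $\bar H$. Let $m=\dim V_j<\ell$. By \cite[Theorem 1.2]{GHT}, the semisimple elements of an irreducible finite subgroup of $\GL_m(\Lambda)$ span the matrix algebra. So $\Lie L$ surjects onto each $\End(V_j)$. The traces of the $V_j$ are linearly independent functions on the semisimple elements, so the determinants give a surjection $L\to\GG_m^d$.

Suppose that the lemma fails. Then $m\geq2$. By Goursat's lemma we may assume that the image of $L$ in $\mathrm{PGL}(V_1)\times\mathrm{PGL}(V_2)$ is the graph of an isomorphism. This is an isomorphism of algebraic groups, because both projections are separable. In suitable bases, either $X_2-X_1$ is scalar for all $X\in\Lie L$, or $X_2+{}^tX_1$ is.

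Let $H'\subseteq\bar H$ have order prime to $\ell$. The image of its group algebra lies in $\Lie L$. Since $\ell$ is odd, every idempotent $e$ of this algebra satisfies $\operatorname{rank}e_2\equiv\pm\operatorname{rank}e_1\pmod m$, with the sign $+$ in the first case and $-$ in the second. Let $b_j$ be the Brauer character of $V_j$. It follows that $(b_2\mp b_1)/m$ is a virtual character on every such $H'$. By Brauer's characterization of characters, it is an integral combination of irreducible Brauer characters of $\bar H$. This is impossible, as $V_1\not\cong V_2$.
\end{proof}

For $A\in\GL_n$ put $s(A)=A\,{}^tA^{-1}$. Let $c$ be even, $0<c<n$, and put $N_c=\binom{\lfloor n/2\rfloor}{c/2}$. The eigenvalues of $s(A)$ form $\lfloor n/2\rfloor$ pairs $\beta^{\pm1}$, together with $1$ if $n$ is odd. So $1$ is an eigenvalue of $\wedge^cs(A)$ with multiplicity at least $N_c$. We call $A$ \emph{$c$-general} if this multiplicity is exactly $N_c$ and $s(A)$ has distinct eigenvalues. This is a nonempty open condition.

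\begin{prop}\label{mono}
\begin{enumerate}
\item $M_0$ contains a maximal torus of $\GL_n$. Its normalizer in $M$ permutes its $n$ weights transitively.
\item If $d=1$, then $M_0=\GL_n$.
\item Let $c$ be even, and assume that $d=1$ or $c=n-1$. There is an outer element $g$ such that $A(g)$ is $c$-general.
\end{enumerate}
\end{prop}
\begin{proof}
By Theorem \ref{deform}(2) and Lemma \ref{levi}, every element of $L=\prod_j\GL(V_j)$ is the reduction of an integral point of $M_0^\circ$. So if an integral function on $\GL_n$ vanishes on $M_0^\circ$, its reduction vanishes on $L$. This proves (2).

It also shows that the coefficients of the characteristic polynomial are algebraically independent on $M_0^\circ$. Hence $M_0^\circ$ has rank $n$. As $M$ is irreducible, $M^\circ$ is reductive of rank $n$, so it is a Levi subgroup. Its blocks are permuted transitively by $M$. This proves (1).

If $d=1$, then (3) follows from (2). Let $c=n-1$, so that $n$ and $d$ are odd. It suffices to make the eigenvalues of $s(A(g))$ distinct. Since $\sF(\zeta_{\ell^\infty})/\sF^+$ is abelian and $d$ is odd, there is $g_0\in\Gal_{\sF^+}\smallsetminus\Gal_\sF$ such that $g_0^2$ permutes the $V_j$ in a single cycle. The reduction $\bar A$ of $A(g_0)$ is then block monomial, and its permutation matrix $C$ is a $d$-cycle. The coset $L\bar A$ contains $C\otimes A'$ for every $A'\in\GL_{n/d}(\Lambda)$. For general $A'$, the matrix $s(C\otimes A')=C^2\otimes s(A')$ has distinct eigenvalues. So the discriminant of $s(XA(g_0))$ does not vanish identically for $X\in M_0$. We take $g=hg_0$ for a suitable $h\in\Gamma_0$.
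\end{proof}

The second part of the next lemma is a variant of the theorem of Boston, Lenstra and Ribet; compare \cite{EG}.

\begin{lemma}\label{eigen}
\begin{enumerate}
\item There is no representation $\sigma$ of $\Gamma$ of dimension $n-1$, over an extension of $\kappa$, such that $\sigma(g)$ and $\rho(g)$ have a common eigenvalue for every $g\in\Gamma_0$.
\item Assume that $d=1$ or $c\in\{1,n-1\}$. Let $\sigma$ be an irreducible finite-dimensional representation of $\Gamma$ over $\kappa$. If for every $g$ each eigenvalue of $\sigma(g)$ is an eigenvalue of $\wedge^c\rho(g)$, then $\sigma\cong\wedge^c\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both conditions pass to Zariski closures. Let $\tilde M_0\subseteq\tilde M$ be the closures of the images of $\Gamma_0$ and $\Gamma$ under $\rho\oplus\sigma$. Let $\tilde T$ be a maximal torus of $\tilde M_0$ in case (1), and of $\tilde M$ in case (2). It surjects onto a maximal torus of $\GL_n$. By Proposition \ref{mono} and the conjugacy of maximal tori, its normalizer $\tilde N$ in $\tilde M$ is transitive on the weights of $\rho$. In case (2) it is also transitive on the weights of $\wedge^c\rho$, which are distinct.

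In case (1), some weight of $\rho$ is a weight of $\sigma$, because $\tilde T$ is irreducible. Then all $n$ of them are, which is absurd.

In case (2), the weights of $\sigma$ are those of $\wedge^c\rho$, all with the same multiplicity $e$. Suppose that $x\in\tilde N$ fixes a weight $\lambda$, and let $\beta$ be an eigenvalue of $x$ on $\sigma_\lambda$. Then $\beta\lambda(t)$ is an eigenvalue of $\wedge^c\rho(xt)$ for all $t\in\tilde T$. So $\lambda$ is the average of some cycle of $x$ on the weights, and this eigenvalue belongs to that cycle. As $\lambda$ is extremal, the cycle is $\{\lambda\}$. Thus $\beta$ is the eigenvalue of $x$ on $(\wedge^c\rho)_\lambda$.

Applying this to the powers of any element of $\tilde N$ gives $\ch\sigma=(\ch\wedge^c\rho)^e$ on $\tilde N$. Every semisimple element of $\tilde M$ is conjugate into $\tilde N$ \cite[7.5]{St}, so the identity holds on $\tilde M$. We conclude by the Brauer--Nesbitt theorem.
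\end{proof}

\section{Unitary groups of Hermitian spaces}\label{s-herm}

In this section $I$ is the unitary group of a definite Hermitian space of dimension $n$ over $\sF$, and $H\subset I$ is the unitary group of a hyperplane. At a split place this inclusion is $\GL_{n-1}\subset\GL_n$. We fix a split place $x\nmid\ell$, and write $\chi_{n-1,x}$ for the polynomial $\chi_{n-1}$ of $H_x$.

\begin{prop}\label{norm}
Let $R$ be a finite commutative $\FF$-algebra. Let $f\in\cA(I)\otimes R$ be a Hecke eigenform at almost all places, with Galois representation $r\colon\Gal_\sF\to\GL_n(R)$. Assume that $\Res(P,\chi_{n-1,x})f=0$ for some monic $P\in R[X]$. Let $\sigma$ be the pseudo-representation of Theorem \ref{galois} for $H$, at a level fixing $f$. Then
$$\Res\big(\ch r(g),\ch\sigma(g)\big)^{n-1}\,f|_H=0\qquad\text{for all }g\in\Gal_{\sF(\zeta_{\ell^\infty})}.$$
\end{prop}
\begin{proof}
Choose a neat subgroup $J=\prod_wJ_w$ of $H(\AAA_f)$ which fixes $f$ and satisfies $\det J\cap\rU_1(\sF^+)=1$. Put $Y=H(\sF^+)\backslash H(\AAA_f)/J^x$. Let $B_x$ be the finite ring of operators on $C^\infty(Y,R)^{J_x}$ generated by $R$ and the coefficients of $\chi_{n-1,x}$. The polynomial
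$$\Phi(t)=\Res\big(P(X),t^{n-1}\chi_{n-1,x}(X/t)\big)\in B_x[t]$$
has invertible leading coefficient. So $B_x[t^{\pm1}]/(\Phi)$ is finite, and $t^N=1$ in this ring for some $N\geq1$. After replacing $N$ by a multiple, we have $\varpi_x^N\in a\det J$ for some $a\in\rU_1(\sF^+)\subset\sF^\times$. The element $a$ has nonzero valuation at $x$.

Now extend scalars to $\Lambda$. Let $w\neq x$ be a split place outside a large finite set. Let $\Delta$ and $J'_w$ be as in Lemma \ref{BZ}, and put $J'=J^wJ'_w$. The finite group
$$C=\rU_1(\sF^+)\backslash\rU_1(\AAA_f)/\det J'$$
contains $\Delta$. If $t\in C$ is the class of $\varpi_x$, then $t^N$ is the image of $a^{-1}$ in $\Delta$.

Let $Y'=H(\sF^+)\backslash H(\AAA_f)/J'^x$. The projection and the determinant give an injection $Y'\to Y\times C$ which is equivariant for $H_x\times\Delta$. Extension by zero therefore embeds $C^\infty(Y',R)$ in the twist of $C^\infty(Y,R)$ by the character $\det\colon H_x\to\Lambda[C]^\times$. On the $J_x$-invariants of this twist, $\Res(P,\chi_{n-1,x})$ acts as $\Phi(t)$.

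By Lemma \ref{BZ}(2) at $w$, we can write $\cR_w^{n-1}f=\Nm f'$ with $f'\in R[I_w]f$ fixed by $J'$. The operator $\Res(P,\chi_{n-1,x})$ commutes with $I_w$, so it kills $f'$. Hence $\Phi(t)f'|_H=0$, and $t^N$ fixes $f'|_H$.

Suppose that $a$ has nontrivial image in $\Delta$. Then $f'|_H$ is fixed by a nontrivial subgroup of the $\ell$-group $\Delta$, so its norm is zero. Moreover $q_w\equiv1\pmod\ell$, so $\cR_w$ is a unit times the resultant of the two Hecke polynomials at $w$. This proves the required identity for $g=\Frob_w$.

By Chebotarev's theorem, the identity holds for every $g\in\Gal_{\sF(\zeta_{\ell^\infty})}$ outside the kernel of the Kummer homomorphism $\Gal_{\sF(\zeta_{\ell^\infty})}\to\ZZ_\ell(1)$ of $a$. This homomorphism is nonzero, since it is ramified at $x$. Its kernel thus has empty interior, and the proposition follows by continuity.
\end{proof}

\begin{thm}\label{herm}
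Suppose that $I$ is identified with $G$ over $\AAA_f^T$, and let $x\in T$. Every irreducible $I_x$-submodule of $\cA(I)_\theta$ is generic.
\end{thm}
\begin{proof}
Let $\pi$ be a non-generic irreducible submodule. By admissibility we may assume that $\TT$ acts on it through $\theta$. After a finite extension of $\cO$, choose $f\in\pi$ which is primitive in the lattice of \S\ref{ss-limit}. Its reduction is a nonzero element of $\cA(I)$, so it is nonzero at some $g_0\in I(\AAA_f)$. Replacing $f$ by an $I_x$-translate, we may assume that $g_{0,x}=1$.

The coefficients of $\chi_n$ act on $\pi$ by integral scalars. Lemma \ref{BZ}(1) therefore gives a monic $P\in\cO[X]$ with $\Res(P,\chi_{n-1,x})f=0$.

Represent $f$ by homomorphisms $\cP_i\to\cA(I)\otimes R_i$. Evaluate them at lifts of the spherical generator of $\cP_i/z$, and translate by $g_0$. After decreasing the $N_i$, still with $N_i\to\infty$, we obtain $\theta_i$-eigenforms $f_i\in\cA(I)\otimes R_i$. They are killed by $\Res(P,\chi_{n-1,x})$, and $f_i(1)\in R_i^\times$.

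Let $B_i$ be the quotient of the Hecke algebra of $H$ over $R_i$ by the annihilator of $f_i|_H$. The map $b\mapsto(bf_i|_H)(1)/f_i(1)$ is an $R_i$-linear retraction of $R_i\to B_i$. Hence $(\prod_iB_i)\otimes_{\prod R_i}\kappa$ is nonzero, and it maps to an algebraically closed field $\kappa'$. The pseudo-representations over the $B_i$ give a representation $\sigma\colon\Gamma\to\GL_{n-1}(\kappa')$. By Proposition \ref{norm}, $\sigma(g)$ and $\rho(g)$ have a common eigenvalue for every $g\in\Gamma_0$. This contradicts Lemma \ref{eigen}(1).
\end{proof}

\section{Hecke transforms of Steinberg representations}\label{s-local}

In this section $E$ is a $p$-adic field with residue field $\FF_q$, we assume that $\ell\nmid|\GL_n(\FF_q)|$, and the coefficient field is $\kappa$.

\subsection{Recollections}
Let $\Bun_n$ be the stack of rank $n$ bundles on the Fargues--Fontaine curve of $E$. Let $j_a\colon[*/J_a]\to\Bun_n$ be the semistable locus of degree $a$. Thus $J_0=\GL_n(E)$, and $J_a$ is the unit group of a division algebra when $a$ is prime to $n$. We use the Hecke operators and the spectral action of \cite[Chapters IX and X]{FS}, normalized so that $T_\std$ raises the degree by one. The \emph{support} of a sheaf is the set of points where its stalk is nonzero.

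A \emph{segment} is a parameter $\phi=\phi_1\oplus\dots\oplus\phi_m$, where the $\phi_i$ are the successive Tate twists of an irreducible representation of $W_E$ of dimension $g=n/m$. The $\phi_i$ are pairwise non-isomorphic, as one sees from their determinants.

Let $\cD_\phi$ be the category of sheaves on $\Bun_n$ which are torsion for the maximal ideal of $\phi$ in the spectral Bernstein center. Choose $\omega\in\kappa[W_E]$ acting on the $\phi_i$ by distinct scalars. Over the completion of the center at $\phi$, the generalized eigenspaces of $\omega$ split the tautological bundle. Lifting matrix units, we can write this bundle as $\bigoplus_iL_i^{\oplus g}$ with line bundles $L_i$. They act on $\cD_\phi$ by commuting autoequivalences $T_i$. For $\nu\in\ZZ^m$ put $T_\nu=\prod_iT_i^{\nu_i}$. Then
\begin{equation}\label{summand}
T_\nu\text{ is a direct summand of }T_{\wedge^c\std}\quad\text{if }0\leq\nu_i\leq g\text{ and }\textstyle\sum_i\nu_i=c.
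\end{equation}

\begin{prop}\label{facts}
\begin{enumerate}
\item The generalized Steinberg representation $\St(\phi)$ is the only generic irreducible representation with parameter $\phi$. If $\phi=\phi'\oplus\phi''$ is cut into two segments, then $\St(\phi')\times\St(\phi'')$ and $\St(\phi'')\times\St(\phi')$ have length two and the same constituents. The representation $\St(\phi)$ is a quotient of one and a submodule of the other.
\item Let $a$ be prime to $n$. The irreducible representations of $J_a$ correspond bijectively to the segments through their parameters. We write them as $\tau_a(\phi)$.
\item For one of the two directions of numbering segments, the same in all ranks,
$$T_1\,j_{0!}\St(\phi)\cong j_{1!}\tau_1(\phi),\qquad T_m\,j_{-1!}\tau_{-1}(\phi)\cong j_{0!}\St(\phi).$$
\end{enumerate}
\end{prop}
\begin{proof}
After an unramified twist everything is defined over $\Lambda$. Part (1) is the banal Zelevinsky classification \cite{MSe}. The compact quotient $J_a/\varpi^\ZZ$ has pro-order prime to $\ell$, so its representations lift to characteristic zero. Part (2) then follows from the Jacquet--Langlands correspondence and its compatibility with the parameters of Fargues and Scholze \cite{HKW}.

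A degree zero modification of length one of $\cO(\pm1/n)$ is trivial. So $T_{\std^\vee}j_{1!}\tau_1$ and $T_\std j_{-1!}\tau_{-1}$ are supported on the trivial bundle. Their stalks are isotypic parts of the compactly supported cohomology of the Drinfeld tower, or equivalently of the Lubin--Tate tower. In characteristic zero this cohomology is computed in \cite{Boyer3,Dat-LT}. It lies in degrees $0,\dots,m-1$, each constituent of the parameter occurs in exactly one degree, and degree $0$ is $\St(\phi)$ tensored with one end of the segment. The integral cohomology is torsion free \cite{Boyer4}, so the same holds modulo $\ell$. Duality of bundles exchanges the two cases and reverses the segment. This gives (3).
\end{proof}

We fix the numbering in (3).

\subsection{Constant terms}
We use the normalized geometric Eisenstein and constant term functors $\Eis$ and $\CT$ of \cite{Tak}, both defined by $*$-pullback and $!$-pushforward. By Theorems 1 and 2 of \cite{Tak}, they respect supports over the spectral Bernstein center. So for $K\in\cD_\phi$, the constant terms along maximal parabolic subgroups decompose into pieces $\CT_I^e(K)$. Here $I\subset\{1,\dots,m\}$, the subbundle has rank $g|I|$ and degree $e$, and its parameter is $\bigoplus_{i\in I}\phi_i$. We put $\nu(I)=\sum_{i\in I}\nu_i$.

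\begin{lemma}\label{CT}
\begin{enumerate}
\item $\CT_I^{e+\nu(I)}(T_\nu K)=0$ if and only if $\CT_I^e(K)=0$.
\item Let $K'$ be a sheaf for a Levi subgroup, whose parameter is given by a partition of the $\phi_i$. Then $T_\nu\Eis(K')$ and $\Eis(T_\nu K')$ have the same support.
\item If $K$ is supported on the trivial bundle, then $\CT_I^e(K)=0$ for $e>0$.
\item If the support of $K$ contains a bundle of degree $a$ which is not semistable, then $\CT_I^e(K)\neq0$ for some $I$ and some $e>a|I|/m$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2) we use the usual filtration argument; see \cite[\S6]{Ham} for Borel subgroups. By transitivity we may assume that the parabolic subgroup is maximal. The functors $\CT\circ T_\std$ and $T_\std\circ\Eis$ are both computed on the stack of length one modifications $\cE'\subset\cE$ with a subbundle $\cE_1\subset\cE$. This stack has two strata. On the closed one the modification changes $\cE/\cE_1$, and on the open one it changes $\cE_1$.

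Each stratum is a torsor under an affine space, possibly of dimension zero, over the correspondence which defines the composite in the other order for one factor of the Levi subgroup. Excision thus gives $W_E$-equivariant filtrations with two steps. Up to shifts, their graded pieces are the composites with the standard Hecke operators of the two factors. The Tate twists are absorbed by the normalization of $\Eis$ and $\CT$. The same holds for $\std^\vee$.

A given generalized eigenvalue of $\omega$ occurs in only one graded piece. So $(T_i^{\pm1})^{\oplus g}$ commutes with $\Eis$ and $\CT$ up to shift, and acts on the factor whose parameter contains $\phi_i$. This proves (1) and (2).

The trivial bundle has no subbundle of positive degree, which gives (3). For (4), write the bundle as $\cE_1\oplus\cE_2$, where $\cE_1$ is the part of largest slope. Every extension of $\cE_2$ by $\cE_1$ splits. By \cite[Proposition V.2.2]{FS}, the stalk of $\CT(K)$ at $(\cE_1,\cE_2)$ is the stalk of $K$, up to a shift and a twist.
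\end{proof}

\subsection{Division algebras of arbitrary invariant}
Let $0<a<n$ be prime to $n$. Define $\nu^a\in\ZZ^m$ by
$$\nu^a_{j+1}+\dots+\nu^a_m=\lfloor a(m-j)/m\rfloor\qquad(0\leq j<m).$$
Then $\sum_i\nu^a_i=a$, $0\leq\nu_i^a\leq g$ and $\nu_1^a\geq1$. For $g=1$ this is the integral approximation of the Newton point which appears in the theory of affine Deligne--Lusztig varieties \cite{HV}.

\begin{thm}\label{local}
There is an integer $s$ such that $T_{\nu^a}\,j_{0!}\St(\phi)\cong j_{a!}\tau_a(\phi)[s]$. If $a=1$, then $s=0$.
\end{thm}
\begin{proof}
The last assertion is Proposition \ref{facts}(3). Put $K=j_{0!}\St(\phi)$, and let $e_1,\dots,e_m$ be the standard basis of $\ZZ^m$. For $P\subseteq\{1,\dots,m-1\}$ put $\alpha_P=\sum_{j\in P}(e_j-e_{j+1})$.

We first claim that $T_{\alpha_P}K$ is supported on the trivial bundle. The set $P$ cuts $\phi$ into segments, with $\phi_j$ and $\phi_{j+1}$ in the same segment when $j\in P$. Call a representation \emph{$P$-induced} if it is the product, in any order, of the Steinberg representations of these segments. Consider the class of representations $\Pi$ for which $T_{\alpha_P}j_{0!}\Pi$ is supported on the trivial bundle.

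On a segment $[i,i']$, the weight $\alpha_P$ is $e_i-e_{i'}$. By Proposition \ref{facts}(3), $T_{i'}^{-1}$ takes the Steinberg representation of this segment to the semistable point of degree $-1$. Then $T_i$ takes it back to the trivial bundle. Extensions of trivial bundles are trivial, so Lemma \ref{CT}(2) shows that our class contains the $P$-induced representations.

Hecke operators commute with colimits, so the class contains any representation with a left resolution by its members. By Proposition \ref{facts}(1), a $(P'\cup\{j\})$-induced representation has a periodic left resolution by $P'$-induced ones. By induction on $P'\supseteq P$, the class contains $\St(\phi)$. This proves the claim.

Given $I$, take $P=\{j<m: j\in I,\ j+1\notin I\}$. Then $\alpha_P(I)=|P|$. By the claim and Lemma \ref{CT}(1) and (3), we have $\CT_I^e(K)=0$ for $e>-|P|$. Therefore
$$\CT_I^e(T_{\nu^a}K)=0\qquad\text{for }e>\nu^a(I)-|P|.$$
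The number $|P|$ counts the maximal intervals of $I$ which do not end at $m$. Any interval $I'$ satisfies $\nu^a(I')<a|I'|/m+1$. If it ends at $m$, it satisfies $\nu^a(I')\leq a|I'|/m$. Summing gives $\nu^a(I)-|P|\leq a|I|/m$. By Lemma \ref{CT}(4), $T_{\nu^a}K=j_{a!}\tau$ for a complex $\tau$ of representations of $J_a$.

The $\phi$-primary representations of $J_a$ form a category equivalent to that of torsion $\kappa[[t]]$-modules, so $\tau$ is the sum of its shifted cohomology groups. Since $T_{\nu^a}$ is an equivalence, $\End(\tau)=\kappa$. Hence $\tau$ is a shift of the simple object $\tau_a(\phi)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s-proof}

We assume (i)--(iii), and keep the deformation fixed in \S\ref{s-def}.

\subsection{Inner forms}
By a \emph{form} we mean an inner form $G'$ of $G$, with an inner identification with $G$ over $\AAA_f^T$, which satisfies two conditions. It is compact at all real places except possibly one, where it has signature $(c,n-c)$. At each $x\in T$ it is split, except that for $x\in\Sigma$ it may be $J_a$ with $a$ prime to $n$. Exchanging the two places of $\sF$ above $x$ changes $a$ into $-a$ modulo $n$.

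Local inner forms can be prescribed freely when $n$ is odd. When $n$ is even, they are subject to one parity condition \cite[\S2]{Clo}. In both cases, we may start from a definite form, replace $J_a$ by $J_{a-c}$ at one place, and change one signature to $(c,n-c)$.

Let $G'$ be indefinite. The homomorphism $z\mapsto\mathrm{diag}((z/\bar z)1_c,1_{n-c})$ defines a Shimura datum of abelian type on the Weil restriction of $G'$. Its reflex field is $\sF$, and its Shimura varieties have dimension $\delta=c(n-c)$. Let $R\Gamma(\Sh)$ be their geometric \'etale cohomology with coefficients in $\FF$, in the limit over all levels. Put
$$C(G')=R\Gamma(\Sh)[\delta]_\theta.$$
The group $\Gamma$ acts on it. For a definite form put $C(G')=\cA(G')_\theta$. In both cases write $H^j(G')=H^j(C(G'))$.

\begin{defn}
A form $G'$ \emph{has the Ihara property} if $H^j(G')=0$ for $j<0$ and if, for each $x\in T$ where $G'$ is split, every irreducible $G'_x$-submodule of $H^0(G')$ is generic.
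\end{defn}

\subsection{Igusa sheaves}
We use the following known description of the cohomology.

\begin{thm}\label{igusa}
Let $G'$ be indefinite. Let $w\nmid2\ell$ be a place of $\sF^+$, and let $\tilde w$ be a place of $\sF$ above it. There is a sheaf $\cF$ on $\Bun_{G'_w}$, with a smooth action of $G'(\AAA_f^w)$, which has the following properties.
\begin{enumerate}
\item Let $j$ be the inclusion of the trivial $G'_w$-bundle. Functorially in a complex $\Pi$ of smooth $G_w'$-modules,
$$R\Hom_{G'_w}\big(\Pi,R\Gamma(\Sh)[\delta](\delta/2)\big)\cong R\Hom(T_{\wedge^c\std}\,j_!\Pi,\cF).$$
This is compatible with the actions of $G'(\AAA_f^w)$ and of the Weil group of $\sF_{\tilde w}$.
\item Let $b$ be the basic point of the component on which $T_{\wedge^c\std}\,j_!\Pi$ lives. The stalk of $\cF$ at $b$ is $\cA(I)$. Here $I$ is the definite inner form with $I_w=J_b$, and it is identified with $G'$ over $\AAA_f^w$ by an inner isomorphism.
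\end{enumerate}
\end{thm}
\begin{proof}
The sheaf $\cF$ is the direct image of the constant sheaf on the Igusa stack. Part (1) is the adjoint form of the cohomology formula in \cite{DHKZ1,DHKZ2}; we fix the sign of the Shimura datum so that $\wedge^c\std$ appears. The Hodge cocharacter is trivial at the other places above the residue characteristic of $w$, so these contribute only classifying stacks. Weil restriction is handled by \cite[\S IX.6]{FS}.

Part (2) is basic uniformization. The product of our datum with a datum for the torus $\sK^\times$ is of PEL type, and its group satisfies the Hasse principle. So \cite[Theorem 6.30]{RZ} applies and gives a single isogeny class. See \cite[\S11]{Zhang} for the translation to Igusa stacks, and \cite{ShW} for general data of abelian type.
\end{proof}

Let $u\in\Sigma$ and $G'_u=J_{a'}$. We identify $\Bun_{G'_u}$ with $\Bun_n$ so that $j=j_{a'}$. Then $I_u=J_{a'+c}$. The operations of \S\ref{ss-limit} involve only places different from $u$. They commute with Hecke operators and with restriction to open strata, because these functors preserve limits and colimits. So we obtain a sheaf $\cF_\theta$ over $\kappa$ for which Theorem \ref{igusa} holds with $C(G')$ and $C(I)$.

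\begin{lemma}\label{ES}
Assume that $d=1$ or $c\in\{1,n-1\}$. Every irreducible $\Gamma$-submodule of $H^j(G')$ is isomorphic to $r_c$, where $r_c$ is a fixed Tate twist of $\wedge^c\rho$ or of its dual.
\end{lemma}
\begin{proof}
Let $w\notin S\cup Q_i$ be split. Apply Theorem \ref{igusa}(1) to $\Pi=\cInd_{K_w}^{G'_w}\FF$. The spectral Bernstein center acts on $\Pi$ through the Satake isomorphism \cite[\S IX.7]{FS}. The Cayley--Hamilton theorem for the bundle $\wedge^c\std$ then gives the Eichler--Shimura relation for $\Frob_w$ on $R\Gamma(\Sh)_i$. Under $\theta_i$, its polynomial becomes the characteristic polynomial of $\Frob_w$ on a fixed Tate twist of $\wedge^c\rho_i$ or of its dual. This defines $r_c$.

Fix a small $K_T$. In the derived category, $\Gal_\sF$ acts on $R\Gamma(\Sh)_i^{K_T}$ through a finite quotient. Given $g=(g_i)\in\Gamma$, we may therefore replace each $g_i$ by a Frobenius element at such a place. It follows that the eigenvalues of $g$ on $H^j(G')^{K_T}$ are eigenvalues of $r_c(g)$. Now apply Lemma \ref{eigen}(2).
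\end{proof}

\subsection{Inert places}
Let $Y$ be the variety $\GL_n$ over $\FF_\ell$, on which $\GL_n$ acts by $A\mapsto gA\,{}^tg$. The matrix $s=s(A)$ is an automorphism of the equivariant bundle $\std$. Let $c$ be even and put
$$p(X)=\ch(\wedge^cs)(X)/(X-1)^{N_c}.$$
The coefficients of $p$ are invariant functions on $Y$.

\begin{lemma}\label{XZ}
Let $A_0\in Y(\kappa)$ be $c$-general. There is an invariant function $D$ with $D(A_0)\neq0$ such that the endomorphism $D\cdot p(\wedge^cs)$ of $\wedge^c\std$ factors equivariantly through the trivial bundle of rank $N_c$.
\end{lemma}
\begin{proof}
View $A$ as an invariant section of $\std\otimes\std$. The images of $s^kA$ in $\wedge^2\std$, for $k\in\ZZ$, are invariant sections. At a $c$-general point, choose an eigenbasis $(e_\beta)$ of $s$. These sections take the form
$$\sum_{\{\beta,\beta^{-1}\}}a_\beta(\beta^{k+1}-\beta^{-k})\,e_\beta\wedge e_{\beta^{-1}},\qquad a_\beta\neq0,$$
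where the sum is over pairs with $\beta\neq\beta^{-1}$. They therefore span the space generated by the $e_\beta\wedge e_{\beta^{-1}}$. Their $(c/2)$-fold products span the $1$-eigenspace of $\wedge^cs$.

Choose $N_c$ products which form a basis at $A_0$. They define a map $\xi\colon\cO_Y^{N_c}\to\wedge^c\std$. The same construction with $A^{-1}$ gives a map $\eta\colon\wedge^c\std\to\cO_Y^{N_c}$. The function $D=\det(\eta\xi)$ is nonzero at $A_0$. Near $A_0$, both $\xi(\eta\xi)^{-1}\eta$ and $p(\wedge^cs)/p(1)$ are the projector onto the $1$-eigenspace. Hence $D\cdot p(\wedge^cs)=p(1)\,\xi\operatorname{adj}(\eta\xi)\,\eta$ on all of $Y$.
\end{proof}

\begin{prop}\label{inert}
Let $G'$ be indefinite with $c$ even, and assume that $d=1$ or $c=n-1$. Suppose that the definite forms which are isomorphic to $G'$ at all finite places have the Ihara property. Then so does $G'$, and $H^j(G')=0$ for $j\neq0$.
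\end{prop}
\begin{proof}
Choose an outer element $g$ with $A(g)$ $c$-general, by Proposition \ref{mono}(3). By Chebotarev's theorem we may take $g=(\Frob_{w_i})$, where the $w_i\notin S$ are inert places at which Theorem \ref{galois}(1) holds for $\rho_i$.

Apply Theorem \ref{igusa} at $w_i$. The Kottwitz invariant takes values in $\ZZ/2$ and $c$ is even, so $b$ is the trivial bundle. Its stalk is $\cA(I)$, where $I$ is definite and is identified with $G'$ over $\AAA_f$. Up to isomorphism there are at most two possibilities for this representation of $G'(\AAA_f)$. Indeed, by the Hasse principle the similitude factor embeds $I^{\mathrm{ad}}(\sF^+)\backslash I^{\mathrm{ad}}(\AAA_f)/I(\AAA_f)$ in $\Gal(\sF/\sF^+)$. So $\cA(I)$ is the same for most $i$.

Evaluation at Frobenius maps the stack of parameters of $G'_{w_i}$ to $[Y/\GL_n]$. Under this map the square of Frobenius acts on $\std$ by $\pm s$, hence on $\wedge^c\std$ by $\wedge^cs$. Invariant functions on $Y$ act on spherical vectors as Hecke operators. Their eigenvalues under $\theta$ are their values at some $A_0\in Y(\kappa)$. By Theorem \ref{galois}, the matrices $s(A_0)$ and $s(A(g))$ have the same eigenvalues up to a common sign. So $A_0$ is $c$-general.

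Apply the spectral action to the factorization in Lemma \ref{XZ}. It does not depend on $i$, so we can pass to the limit. Let $\gamma$ be the action of $g^2$ on $H^j(G')(\delta/2)$, and evaluate the coefficients of $p$ at $A_0$. We find that $p(\gamma^{\pm1})$ factors $G'_T$-equivariantly as
$$H^j(G')\longrightarrow H^j(I)^{\oplus N_c}\longrightarrow H^j(G').$$

By Lemma \ref{ES}, every nonzero $\Gamma$-stable subspace of $H^j(G')$ contains $r_c$. On $r_c$, the eigenvalues of $\gamma$ are those of $\wedge^cs(A_0)$, so $1$ is among them. Since $p(1)\neq0$, the first arrow is nonzero on every such subspace. For $j\neq0$ this gives $H^j(G')=0$. For $j=0$, apply it to the sum of all submodules isomorphic to a given irreducible representation $\pi$ of $G'_x$. We see that if $\pi$ embeds in $H^0(G')$, then it embeds in $H^0(I)$.
\end{proof}

\subsection{Ramified places}
Fix $u\in\Sigma$. Let $G'$ be indefinite, with $G'_u=J_{a'}$, and let $I$ be the definite form given by Theorem \ref{igusa} at $u$. Let $\phi$ be a segment, and replace $\cF_\theta$ by its $\phi$-torsion part. For each $\nu$ as in \eqref{summand}, we obtain a $G'_T$-stable direct summand $C_\nu$ of the $\phi$-primary part of $C(G')$. For $\phi$-primary $\Pi$ it satisfies
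\begin{equation}\label{transfer}
R\Hom_{J_{a'}}(\Pi,C_\nu)\cong R\Hom(T_\nu\,j_{a'!}\Pi,\cF_\theta).
\end{equation}

\begin{prop}\label{down}
Assume that $a'\in\{0,1\}$, and that $a=a'+c$ is less than $n$ and prime to $n$. Assume that $G'$ has the Ihara property. If $a\neq1$, assume also that $H^j(G')=0$ for $j\neq0$. Then $I$ has the Ihara property.
\end{prop}
\begin{proof}
Let $\pi$ be an irreducible $I_x$-submodule of $H^0(I)$, where $I$ is split at $x$. By admissibility, $\pi\otimes\tau$ embeds in $H^0(I)$ for some $\tau=\tau_a(\phi)$. Put $\tau'=\St(\phi)$ if $a'=0$, and $\tau'=\tau_1(\phi)$ if $a'=1$. The weight $\nu=\nu^a-a'e_1$ satisfies the conditions in \eqref{summand}. Theorem \ref{local} gives $T_\nu j_{a'!}\tau'\cong j_{a!}\tau[s]$. So \eqref{transfer} becomes an $I_x$-equivariant isomorphism
$$R\Hom_{J_{a'}}(\tau',C_\nu)\cong R\Hom_{J_a}(\tau,H^0(I))[-s].$$
The lowest nonzero cohomology of the right side is in degree $s$. In particular $C_\nu\neq0$.

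We claim that $s=0$. This is known if $a=1$. Otherwise $C_\nu$ is a nonzero admissible representation in degree $0$, so it has an irreducible $J_{a'}$-submodule with parameter $\phi$. If $a'=1$, this submodule is $\tau'$ by Proposition \ref{facts}(2). If $a'=0$, it is generic by the Ihara property of $G'$ at $u$, so again it is $\tau'$. Thus the lowest cohomology of the left side is in degree $0$, which proves the claim.

It follows that $\pi$ embeds in $\Hom(\tau',H^0(C_\nu))$, and hence in $H^0(G')$. So $\pi$ is generic.
\end{proof}

\begin{prop}\label{up}
Assume that $c=1$ and $a'=-1$, so that $I$ is split at $u$. If $I$ has the Ihara property, then so does $G'$.
\end{prop}
\begin{proof}
Let $j$ be the lowest degree with $H^j(G')\neq0$; if there is none, there is nothing to prove. Let $\tau=\tau_{-1}(\phi)$, and let $W$ be a nonzero $\Gamma$-stable subspace of $\Hom(\tau,H^j(G'))$. By Lemma \ref{ES}, it contains the $n$-dimensional representation $r_1$.

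By Theorem \ref{galois}(1) for $G$, the semisimplification of $\rho_\fm|_{W_{\sF_u}}$ is a segment. So $r_1|_{W_{\sF_u}}$ is multiplicity free. By Theorem \ref{igusa}(1) and the Cayley--Hamilton theorem, its constituents are among the $\phi_i$, after the fixed twist and duality. Comparing dimensions, we see that every $\phi_i$ occurs. So $W$ meets the generalized eigenspace of $\omega$ belonging to $\phi_m$. By \eqref{transfer} and Proposition \ref{facts}(3), this eigenspace is
$$\Hom(\tau,H^j(C_{e_m}))^{\oplus g}\cong\mathrm{Ext}^j_{\GL_n(\sF_u)}(\St(\phi),H^0(I))^{\oplus g}.$$
Since $H^j(G')$ contains some $\tau$, we get $j\geq0$.

If an irreducible representation $\pi$ of $G'_x$ embeds in $H^0(G')$, then it embeds in $\Hom(\tau,H^0(G'))$ for some $\tau$. Take $W$ to be the sum of all its copies there. We conclude that $\pi$ embeds in $H^0(I)$, so it is generic.
\end{proof}

\subsection{End of the proof}
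Consider all definite forms $I$ such that $n$ is odd or $I$ is non-split at an even number of places of $\Sigma$. If $d>1$, we also require that $I$ be $J_{\pm1}$ at those places. By (i)--(iii), the group $G$ is one of these forms. We prove that they all have the Ihara property. The induction is first on the number of non-split places in $\Sigma$, and then on the number of those where $I$ is not $J_{\pm1}$.

If there is no non-split place, then $I$ comes from a Hermitian space, and Theorem \ref{herm} applies. Otherwise we construct an indefinite form $G'$ by changing $I$ at one real place and at one place $u\in\Sigma$. We choose its identification with $G$ over $\AAA_f^T$ so that Theorem \ref{igusa} at $u$ returns the given form $I$.

\emph{Case 1: $n$ is odd.} Let $I_u=J_a$ with $0<a<n$. Choose the place of $\sF$ above $u$ so that $a$ is even. If $d>1$, then $a=n-1$. Let $G'$ be split at $u$, with $c=a$. The induction hypothesis and Proposition \ref{inert} show that $G'$ has the Ihara property and has cohomology only in degree $0$. Now apply Proposition \ref{down}.

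\emph{Case 2: $n$ is even, and $I_u=J_a$ with $1<a<n-1$ for some $u$.} Then $a$ is odd and $d=1$. Let $G'_u=J_1$ and $c=a-1$. Again apply the induction hypothesis, Proposition \ref{inert} and Proposition \ref{down}.

\emph{Case 3: $n$ is even, and $I$ is $J_{\pm1}$ at all its non-split places in $\Sigma$.} Choose two such places $u$ and $u'$, and choose places of $\sF$ above them so that $I_u=J_1$ and $I_{u'}=J_{-1}$. Let $G'$ be split at $u$, with $c=1$. The definite form attached to $G'$ at $u'$ is split at both $u$ and $u'$, so it has the Ihara property by induction. Proposition \ref{up} at $u'$ gives the property for $G'$. Proposition \ref{down} at $u$ then gives it for $I$.

This completes the induction, and $G$ has the Ihara property. Finally, let $\pi$ be an irreducible $\GL_n(\sF_v)$-submodule of $\cA(K^v)_\fm$, and take the deformation that Theorem \ref{deform} attaches to $\pi$. Then $\pi\otimes\kappa$ embeds in $H^0(G)$, so $\pi$ is generic. This proves Theorem \ref{main}, and with it Corollary \ref{cor-main}. \qed

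\begin{thebibliography}{DHKZ26}
\bibitem[ACC+23]{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le Hung, J.~Newton, P.~Scholze, R.~Taylor, J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem[Boy09]{Boyer3} P.~Boyer, \emph{Monodromie du faisceau pervers des cycles \'evanescents de quelques vari\'et\'es de Shimura simples}, Invent. Math. 177 (2009).
\bibitem[Boy22]{Boyer1} P.~Boyer, \emph{Ihara lemma and level rising in higher dimension}, J. Inst. Math. Jussieu 21 (2022).
\bibitem[Boy23a]{Boyer4} P.~Boyer, \emph{La cohomologie des espaces de Lubin--Tate est libre}, Duke Math. J. 172 (2023); arXiv:1309.1946.
\bibitem[Boy23b]{Boyer2} P.~Boyer, \emph{Ihara's lemma for $\GL_d$: the limit case}, arXiv:2304.11351; another version is entitled \emph{Ihara's lemma and integral modularity lifting in higher rank}.
\bibitem[BS91]{BS} M.~Burger, P.~Sarnak, \emph{Ramanujan duals II}, Invent. Math. 106 (1991).
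\bibitem[Clo91]{Clo} L.~Clozel, \emph{Repr\'esentations galoisiennes associ\'ees aux repr\'esentations automorphes autoduales de $\GL(n)$}, Publ. Math. IH\'ES 73 (1991).
\bibitem[CHT08]{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[DHKZ24]{DHKZ1} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.
\bibitem[DHKZ26]{DHKZ2} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[Dat07]{Dat-LT} J.-F.~Dat, \emph{Th\'eorie de Lubin--Tate non-ab\'elienne et repr\'esentations elliptiques}, Invent. Math. 169 (2007).
\bibitem[Dat09]{Dat-fin} J.-F.~Dat, \emph{Finitude pour les repr\'esentations lisses de groupes $p$-adiques}, J. Inst. Math. Jussieu 8 (2009).
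\bibitem[EG15]{EG} M.~Emerton, T.~Gee, \emph{$p$-adic Hodge-theoretic properties of \'etale cohomology with mod $p$ coefficients, and the cohomology of Shimura varieties}, Algebra Number Theory 9 (2015).
\bibitem[FS21]{FS} L.~Fargues, P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[Gue11]{Guer} L.~Guerberoff, \emph{Modularity lifting theorems for Galois representations of unitary type}, Compos. Math. 147 (2011).
\bibitem[GHT15]{GHT} R.~Guralnick, F.~Herzig, P.~H.~Tiep, \emph{Adequate groups of low degree}, Algebra Number Theory 9 (2015).
\bibitem[HV18]{HV} P.~Hamacher, E.~Viehmann, \emph{Irreducible components of minuscule affine Deligne--Lusztig varieties}, Algebra Number Theory 12 (2018).
\bibitem[Ham22]{Ham} L.~Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shin's averaging formula}, arXiv:2209.08175.
\bibitem[HKW22]{HKW} D.~Hansen, T.~Kaletha, J.~Weinstein, \emph{On the Kottwitz conjecture for local shtuka spaces}, Forum Math. Pi 10 (2022).
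\bibitem[HM18]{HM} D.~Helm, G.~Moss, \emph{Converse theorems and the local Langlands correspondence in families}, Invent. Math. 214 (2018).
\bibitem[Iha75]{Ihara} Y.~Ihara, \emph{On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975.
\bibitem[MS21]{MS} J.~Manning, J.~Shotton, \emph{Ihara's lemma for Shimura curves over totally real fields via patching}, Math. Ann. 379 (2021).
\bibitem[MS13]{MSe} A.~M\'inguez, V.~S\'echerre, \emph{Repr\'esentations banales de $\GL_m(D)$}, Compos. Math. 149 (2013).
\bibitem[RZ96]{RZ} M.~Rapoport, Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, 1996.
\bibitem[Rib90]{Ribet} K.~Ribet, \emph{On modular representations of $\Gal(\overline\QQ/\QQ)$ arising from modular forms}, Invent. Math. 100 (1990).
\bibitem[Sch18]{Scholze} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
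\bibitem[SW26]{ShW} X.~Shen, P.~Wu, \emph{On $p$-adic uniformization of Shimura varieties}, arXiv:2611.40550.
\bibitem[SW99]{SW} C.~Skinner, A.~Wiles, \emph{Residually reducible representations and modular forms}, Publ. Math. IH\'ES 89 (1999).
\bibitem[Ste68]{St} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).
\bibitem[Tak24]{Tak} Y.~Takaya, \emph{Second adjointness and cuspidal supports at the categorical level}, arXiv:2408.04582.
\bibitem[Vig96]{Vig} M.-F.~Vign\'eras, \emph{Repr\'esentations $l$-modulaires d'un groupe r\'eductif $p$-adique avec $l\neq p$}, Progr. Math. 137, 1996.
\bibitem[Vig05]{Vig2} M.-F.~Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular $\overline\FF_p$-representations}, Math. Ann. 331 (2005).
\bibitem[XZ17]{XZ} L.~Xiao, X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\bibitem[Yan25]{Yang} X.~Yang, \emph{On Ihara's lemma for definite unitary groups}, arXiv:2504.07504.
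\bibitem[Zha23]{Zhang} M.~Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.
\end{thebibliography}
\end{document}
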